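\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\epsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title{On the lattice point problem for convex bodies in $\mathbb{R}^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the optimal bound $O(t^{d-2})$ in the lattice point problem for all smooth convex bodies of positive curvature in $\R^d$, $d\ge 7$. For $d=6$ we obtain the same bound up to a factor $t^\e$, and for $d=3,4,5$ we improve the known exponents. The main step is a sharp mean value estimate for quadratic Weyl sums over a thin set of coefficients.
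\end{abstract}

\maketitle

\section{Introduction}

Small cap estimates are mean value theorems for Weyl sums whose coefficients range over a thin part of the torus. Their systematic study began with Demeter, Guth and Wang \cite{DGW}. Sharp estimates for cubic sums with a small leading coefficient were proved by Guth--Maldague \cite{GM} and Maldague--Oh \cite{MO}, and higher degrees were treated by Jeong--Oh \cite{JO}. Thin sets matter because the Taylor coefficients of a smooth phase fill only a thin set, and estimates of this kind underlie the recent progress on the Gauss circle problem \cite{LY,CGZZ,Wang}. In this paper we prove a mean value estimate over the thin sets that arise from phases in $d$ variables. It determines the exponent in the lattice point problem for convex bodies in every dimension $d\ge6$.

Let $\Omega\subset\R^d$ be a compact convex body whose boundary is $C^\infty$ and has positive Gaussian curvature. Define
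\[
E(t):=\sup_{b\in\R^d}\big|\#\big(\Z^d\cap(t\Omega+b)\big)-|\Omega|t^d\big|,\qquad t\ge2 .
\]

\begin{theorem}\label{thm:main}
For $d\ge7$, we have
\[
E(t)\le C_\Omega\, t^{d-2}.
\]
For $3\le d\le6$ and $\e>0$, we have $E(t)\le C_{\Omega,\e}\,t^{d-2+\beta_d+\e}$, where
\[
\beta_6=0,\qquad \beta_5=\tfrac18,\qquad \beta_4=\tfrac27,\qquad \beta_3=\tfrac49 .
\]
\end{theorem}

The exponent $d-2$ cannot be lowered, as we recall in \S\ref{sharp}. It is the conjectured exponent for all $d\ge3$; see \cite{IKKN} for a survey of the problem. Hlawka \cite{Hl} proved the bound with $\beta_d=\frac2{d+1}$ in 1950. This was improved by Kr\"atzel--Nowak \cite{KN}, M\"uller \cite{Mu} and Guo \cite{Guo}. To our knowledge the best previous exponents are those of Guo,
\[
\beta_3=\frac{73}{158},\qquad \beta_d=\frac{d^2+3d+8}{d^3+d^2+5d+4}\quad(d\ge4),
\]
so the conjecture was open in every dimension. For ellipsoids, the bound $O(t^{d-2})$ is due to Bentkus--G\"otze \cite{BG1} for $d\ge9$ and to G\"otze \cite{Go} for $d\ge5$. We do not reach the conjectured exponent for $d=3,4,5$, and we prove nothing about $d=2$.

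We can also identify the analytic bodies for which Theorem \ref{thm:main} is attained. An ellipsoid is \emph{rational} if its quadratic form is a real multiple of an integral form.

\begin{theorem}\label{thm:rigid}
Let $d\ge7$ and let $\partial\Omega$ be real analytic. Then $E(t)=o(t^{d-2})$ if and only if $\Omega$ is not a rational ellipsoid.
\end{theorem}

For ellipsoids this dichotomy was found in \cite{BG2,Go}.

We now describe the mean value estimate. We identify a cubic form $C$ on $\R^d$ with a symmetric trilinear form, and write $C(z)$ for the symmetric matrix of $C(z,\cdot,\cdot)$.

\begin{definition}\label{def:nd}
A cubic form $C$ is nondegenerate if
\begin{enumerate}
\item[(a)] $C(z)$ is invertible for some $z\in\R^d$, and
\item[(b)] $C(z)$ has rank at least two for every $z\in\R^d\setminus\{0\}$.
\end{enumerate}
A smooth real function $\phi$ is nondegenerate if $D^3\phi(x)$ is nondegenerate for every $x$ in its domain.
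\end{definition}

Both conditions are open. We will see that the support function of $\Omega$ is always nondegenerate. For a real symmetric matrix $S$ and $N\ge1$, define
\[
\Theta_N(S):=\sup_{W,\xi,b}\Big|\sum_{k\in\Z^d}W\Big(\frac{k-\xi}N\Big)e\big(\tfrac12k\cdot Sk+b\cdot k\big)\Big|.
\]
Here $\xi,b\in\R^d$, and $W$ runs over functions supported in the unit ball with $\|W\|_{C^{2d+1}}\le1$.

\begin{theorem}\label{thm:mean}
Let $d\ge3$, and let $\phi$ be nondegenerate on a neighborhood of a compact set $K\subset\R^d$. Let $0<\kappa\le\frac d2$ with $\kappa\ge\frac d2-3$. For $\lambda>0$ put $r=\max(1,\lambda^{-1/2})$. Then for all $N\ge r$,
\begin{equation}\label{eq:mean}
\int_K\Theta_N\big(\lambda D^2\phi(x)\big)\,dx\lesssim N^d\Big(\frac Nr\Big)^{\kappa-\frac d2}.
\end{equation}
The implicit constant does not depend on $\lambda$ or $N$, and it is uniform under $C^\infty$-small perturbations of $\phi$.
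\end{theorem}

For $\lambda\ge1$ the bound reads $N^{d/2+\e}+N^{d-3}$. As in the small cap theorems, one term comes from square root cancellation and the other from constructive interference. The matrices $\lambda D^2\phi(x)$ form a set of dimension $d$ in a space of dimension $\frac{d(d+1)}2$.

We apply Theorem \ref{thm:mean} on boxes where the cubic coefficients have size $N^{-3}$, which is the case $\sigma=3$ in the notation of \cite{MO}. In the critical range these boxes have side $N\sim t^{1/3}$, and the saving $N^{-3}$ is exactly the factor $t^{-1}$ that Theorem \ref{thm:main} requires.

The proof uses the geometry of numbers and no decoupling. The heights of lattices, and the inequality between heights of different ranks, come from Eskin--Margulis--Mozes \cite{EMM}. Their use in estimating theta sums without loss is due to G\"otze and Margulis; see \cite{BGHM}. There the matrix moves on a line, and such an average saves at most $N^{-2}$. The main new point is Lemma \ref{lem:one}, which shows that condition (b) saves one more power of $N$. Nonvanishing determinants as in condition (a) were used for support functions by M\"uller \cite{Mu}.

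Convexity is not needed to count lattice points near a hypersurface.

\begin{proposition}\label{prop:near}
Let $\Sigma$ be a compact subset of a smooth hypersurface in $\R^d$ with nonvanishing Gaussian curvature. For $d\ge7$, $t\ge2$ and $0\le\delta\le1$, we have
\[
\#\{k\in\Z^d:\operatorname{dist}(k,t\Sigma)\le\delta\}\lesssim\delta t^{d-1}+t^{d-2}.
\]
For $d=6$ the same holds with $t^{4+\e}$ as the last term.
\end{proposition}

On average over integers $t$, and up to a factor $t^\e$, this bound is a theorem of Huang \cite{Hu}.

\subsection{Sharpness of theorems}\label{sharp}
Let $\Omega=\{x:x\cdot Qx\le c\}$ with $Q$ integral. The number of lattice points in $t\Omega$ is constant while $ct^2$ moves between two consecutive integers, and during this time the volume grows by $\sim t^{d-2}$. Hence $E(t)\ne o(t^{d-2})$. This shows that Theorem \ref{thm:main} is sharp for $d\ge7$, and sharp up to $t^\e$ for $d=6$. It also proves one direction of Theorem \ref{thm:rigid}.

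Next consider Theorem \ref{thm:mean} with $\lambda=1$. Parseval's identity in $b$ gives $\Theta_N(S)\gtrsim N^{d/2}$ for every $S$. For the other term take $\phi(x)=|x|$, and write $\omega=x/|x|$. If $\big||x|-\frac12\big|\le N^{-2}$, then
\[
\tfrac12k\cdot D^2\phi(x)k=|k|^2-(\omega\cdot k)^2+Q_x(k/N),
\]
where $Q_x$ is a bounded quadratic form. The first term is an integer, and the last can be absorbed into $W$. By stationary phase, the mean of $e(-(\omega\cdot k)^2)$ over $\omega$ is $c|k|^{-1}+O(|k|^{-2})$ with $c\neq0$. So the mean of $\Theta_N$ over this shell is $\gtrsim N^{d-1}$, and the shell contributes $\gtrsim N^{d-3}$.

\subsection{Notations}
We write $e(x)=e^{2\pi ix}$. The relation $A\lesssim B$ means that $A\le CB$, and $A\sim B$ means that $A\lesssim B\lesssim A$. Constants may depend on $d,\e,\kappa$ and on the fixed data $\Omega,\Sigma,\phi,K$. For a symmetric matrix $Q$ and a cubic form $C$, we put $Q[z]=z\cdot Qz$ and $C[z]=C(z,z,z)$. Exterior powers carry their Euclidean norms. A vector of the form $v_1\wedge\dots\wedge v_i$ is called decomposable.

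\section{Reduction to the mean value estimate}

In this section we assume Theorem \ref{thm:mean} and deduce Theorem \ref{thm:main}.

\begin{lemma}\label{lem:hom}
Let $d\ge3$, and let $H$ be smooth and homogeneous of degree one on an open cone in $\R^d\setminus\{0\}$. If $D^2H$ has rank $d-1$ everywhere, then $H$ is nondegenerate.
\end{lemma}

\begin{proof}
Fix $x$, and put $Q=D^2H(x)$ and $C=D^3H(x)$. Euler's identity gives
\begin{equation}\label{eq:euler}
Qx=0,\qquad C(x)=-Q,\qquad C(z)x=-Qz .
\end{equation}
If $z$ is a nonzero multiple of $x$, then $C(z)$ has rank $d-1$. If $z\notin\R x$, then $C(z)x\ne0$ and $x\cdot C(z)x=0$. This is impossible for a symmetric matrix of rank at most one, so (b) holds.

Let $Q_0$ be the restriction of $Q$ to $x^\perp$, and choose $y\in x^\perp$ with $Q[y]\ne0$. In a basis made of $x$ and an orthonormal basis of $x^\perp$, the form $C(-x+\tau y)$ has the matrix
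\[
\begin{pmatrix}0&-\tau(Q_0y)^T\\ -\tau Q_0y&Q_0+O(\tau)\end{pmatrix}.
\]
Its determinant is $-\tau^2Q[y]\det Q_0+O(\tau^3)$, which is nonzero for small $\tau\ne0$. This gives (a).
\end{proof}

Theorem \ref{thm:mean} implies the following third derivative test.

\begin{proposition}\label{prop:third}
Let $\phi$ and $\kappa$ be as in Theorem \ref{thm:mean}. Let $\psi$ be supported in a fixed compact subset of the domain of $\phi$, with $\|\psi\|_{C^{2d+1}}\lesssim1$. For $T,U\ge1$ put $L=\min(UT^{-1/3},T^{1/6})$. Then, uniformly in $b\in\R^d$,
\begin{equation}\label{eq:third}
U^{-d}\Big|\sum_{k\in\Z^d}\psi(k/U)\,e\big(T\phi(k/U)+b\cdot k\big)\Big|\lesssim L^{\kappa-\frac d2}.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $L\ge1$. Put $N=UT^{-1/3}$ and $\lambda=TU^{-2}$, so that $1\le N\le U$ and $L=N/r$. Let $\chi$ be a smooth function with integral one, supported in a small ball about the origin. We insert the identity
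\[
1=\Big(\frac UN\Big)^d\int\chi\Big(\frac{k-Ux}N\Big)dx
\]
into the sum. Only points $x$ in a small compact neighborhood $K$ of the support of $\psi$ contribute. With $y=(k-Ux)/N$, Taylor's formula gives
\[
T\phi(k/U)=\tfrac\lambda2\,k\cdot D^2\phi(x)k+(\text{an affine function of }k)+R_x(y).
\]
Since $T(N/U)^3=1$ and $N\le U$, the derivatives of $R_x$ are bounded on the support of $\chi$. Thus $\chi(y)\psi(x+Ny/U)e(R_x(y))$ is a bounded multiple of a weight $W(y)$ allowed in the definition of $\Theta_N$. It follows that
\begin{equation}\label{eq:local}
\text{L.H.S. of \eqref{eq:third}}\lesssim N^{-d}\int_K\Theta_N\big(\lambda D^2\phi(x)\big)\,dx .
\end{equation}
Now apply \eqref{eq:mean}.
\end{proof}

\begin{proof}[Proof that Theorem \ref{thm:mean} implies Theorem \ref{thm:main}]
We may assume that the origin is interior to $\Omega$. The support function $H(\xi)=\sup_{x\in\Omega}x\cdot\xi$ satisfies the hypotheses of Lemma \ref{lem:hom}. By stationary phase \cite[Corollary 7.7.15]{Ho},
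\begin{equation}\label{eq:herz}
\widehat{1_\Omega}(\xi)=\sum_\pm a_\pm(\xi)\,e(\mp H(\pm\xi))+O\big(|\xi|^{-\frac{d+3}2}\big),\qquad|\xi|\ge1,
\end{equation}
where $a_\pm$ are smooth and homogeneous of degree $-\frac{d+1}2$.

Let $\rho\ge0$ be smooth, with integral one and support in $\Omega\cap(-\Omega)$. For $V\ge1$ put $\rho_V(x)=V^d\rho(Vx)$. By convexity,
\[
1_{(t-1/V)\Omega}*\rho_V\le1_{t\Omega}\le1_{(t+1/V)\Omega}*\rho_V .
\]
For $s=t\pm1/V$, Poisson summation gives
\[
\sum_k1_{s\Omega}*\rho_V(k-b)=|\Omega|s^d+\sum_{k\ne0}s^d\,\widehat{1_\Omega}(sk)\,\widehat\rho(k/V)\,e(-b\cdot k).
\]
We insert \eqref{eq:herz} and a smooth dyadic partition of unity, and obtain
\begin{equation}\label{eq:basic}
E(t)\lesssim\frac{t^{d-1}}V+(tV)^{\frac{d-3}2}\log(2V)+\sum_{U\ge1\text{ dyadic}}(tU)^{\frac{d-1}2}\Big(1+\frac UV\Big)^{-d}\cS(U).
\end{equation}
Here
\[
\cS(U):=\sup U^{-d}\Big|\sum_k\psi(k/U)\,e\big(sH(k)+b\cdot k\big)\Big|,
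\]
and the supremum is over $t/2\le s\le2t$, $b\in\R^d$, and $\psi$ supported in $\{\frac12\le|x|\le2\}$ with $\|\psi\|_{C^{2d+1}}\le1$. We always take $V\lesssim t$, so the second term of \eqref{eq:basic} is $o(t^{d-2})$. Proposition \ref{prop:third} with $\phi=H$ and $T=sU$ gives
\begin{equation}\label{eq:SU}
\cS(U)\lesssim\min\big(U^2t^{-1},(tU)^{1/2}\big)^{\frac\kappa3-\frac d6}.
\end{equation}

Suppose that $d\ge7$. We take $\kappa=\frac d2-3$ and find that
\begin{equation}\label{eq:terms}
(tU)^{\frac{d-1}2}\cS(U)\lesssim
\begin{cases}
t^{d-2}(U/t)^{\frac{d-5}2}&\text{if }U\le t,\\
t^{d-2}(U/t)^{\frac{d-2}2}&\text{if }U\ge t.
\end{cases}
\end{equation}
With $V=t$, the sum in \eqref{eq:basic} is bounded by two geometric series, and $E(t)\lesssim t^{d-2}$.

Suppose that $4\le d\le6$. We take $\kappa$ small and $V\le t$. After inserting \eqref{eq:SU}, the sum in \eqref{eq:basic} is dominated by the term $U\sim V$. Hence
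\[
E(t)\lesssim\frac{t^{d-1}}V+t^\e(tV)^{\frac{d-1}2}\Big(\frac t{V^2}\Big)^{\frac d6}.
\]
The choice $V=t^{\frac{2d-3}{d+3}}$ gives $\beta_d=\frac{6-d}{d+3}$, as claimed.

Finally let $d=3$, and assume that $t$ is large. We difference once before using Proposition \ref{prop:third}. By Euler's identity, $D^3\partial_vH(x_0)=-2D^3H(x_0)$ when $v=x_0$. Nondegeneracy is open and invariant under scalar multiples. So for every $x_0\neq0$ there is $v\in\Z^3$ such that $\partial_vH$ is nondegenerate near $x_0$. After a finite partition of unity, we may assume that one $v$ works near the whole support of $\psi$.

Let $U\ge t^{1/3}$ and $J=\lfloor Ut^{-1/3}\rfloor$. We apply the Weyl--van der Corput inequality with the shifts $jv$, $|j|<J$. The differenced phases are, up to constants,
\[
s\big(H(k+jv)-H(k)\big)=sj\,\phi_{j/U}(k/U),\qquad\phi_\tau(x):=\frac{H(x+\tau v)-H(x)}\tau .
\]
Since $|j|/U\le t^{-1/3}$, the function $\phi_{j/U}$ is a small perturbation of $\partial_vH$. Proposition \ref{prop:third} with $T=s|j|$ gives
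\[
\cS(U)^2\lesssim\frac1J+(tU)^\e\Big(\Big(\frac{tJ}{U^3}\Big)^{\frac12}+t^{-\frac14}\Big)\lesssim(tU)^\e\Big(\frac{t^{1/3}}U+t^{-\frac14}\Big).
\]
The final bound is trivial for $U<t^{1/3}$. Therefore \eqref{eq:basic} yields
\[
E(t)\lesssim t^2V^{-1}+t^\e\big(t^{7/6}V^{1/2}+t^{7/8}V\big).
\]
Taking $V=t^{5/9}$, we get $E(t)\lesssim t^{13/9+\e}$.
\end{proof}

\section{Preliminary}

\subsection{Heights of lattices}
Write points of $\R^{2d}$ as $(y,m)$ with $y,m\in\R^d$. For $a>0$ and a symmetric matrix $S$, define the symplectic maps
\[
g_a(y,m):=(a^{-1}y,am),\qquad u_S(y,m):=(y,m+Sy).
\]
They satisfy $u_Su_{S'}=u_{S+S'}$ and $g_au_S=u_{a^2S}\,g_a$.

A subgroup $\Delta\subset\Z^{2d}$ is primitive if it contains all integer points of its real span. Let $v_\Delta$ be the wedge product of a basis of $\Delta$. For a symplectic map $h$, the number $|hv_\Delta|$ is the covolume of $h\Delta$ in its span. Define
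\[
\alpha_i(h):=\max\{|hv_\Delta|^{-1}:\Delta\text{ primitive of rank }i\},\qquad\alpha(h):=\max_{0\le i\le2d}\alpha_i(h),
\]
with $\alpha_0=\alpha_{2d}=1$. These heights depend only on the lattice $h\Z^{2d}$.

We use two standard facts. A primitive subgroup of a unimodular lattice has the same covolume as its annihilator in the dual lattice. Since $h$ is symplectic, $h\Z^{2d}$ is isometric to its dual, and so
\begin{equation}\label{eq:dual}
\alpha_i(h)=\alpha_{2d-i}(h).
\end{equation}
Also, the product of the covolumes of two primitive subgroups is at least the product of the covolumes of their intersection and their sum \cite[Lemma 5.6]{EMM}. Hence, if $\Delta\ne\Delta'$ are primitive of rank $i$, there is $l\ge1$ such that
\begin{equation}\label{eq:submod}
|hv_\Delta|^{-1}|hv_{\Delta'}|^{-1}\le\alpha_{i-l}(h)\,\alpha_{i+l}(h).
\end{equation}

The next lemma is Weyl's inequality in the language of lattices; compare \cite{Go,BGHM}.

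\begin{lemma}\label{lem:weyl}
We have $\Theta_N(S)\lesssim N^{d/2}\alpha(g_Nu_S)^{1/2}$.
\end{lemma}

\begin{proof}
Let $\Lambda=g_Nu_S\Z^{2d}$. Square the sum and write the two variables as $k+y$ and $k$. For fixed $y$ the phase is linear in $k$, with frequency $Sy$. Poisson summation in $k$ gives
\[
\Theta_N(S)^2\lesssim N^d\sum_{|y|\le2N}\sum_{m\in\Z^d}(1+N|m+Sy|)^{-2d-1}\lesssim N^d\sum_{p\in\Lambda}(1+|p|)^{-2d-1}.
\]
Let $n$ be the number of points of $\Lambda$ in the closed unit ball. Every ball of radius $\frac12$ contains at most $n$ points of $\Lambda$, so the last sum is $O(n)$. Let $F$ be the span of these $n$ points. The Voronoi cells of $\Lambda\cap F$ in $F$ have diameter $O(1)$. Hence $n$ times the covolume of $\Lambda\cap F$ is $O(1)$, and $n\lesssim\alpha(g_Nu_S)$.
\end{proof}

\subsection{Weights}
Let $1\le i\le d$. The space $\bigwedge^i\R^{2d}$ is the orthogonal sum of the spaces $\mathcal V_w$ on which $g_a$ acts by $a^w$. The weight $w$ runs over $-i,-i+2,\dots,i$. We write $v_w$ for the component of $v$ in $\mathcal V_w$. The \emph{top weight} of $v\ne0$ is the largest $w$ with $v_w\neq0$.

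Let $X_S$ be the derivation of the exterior algebra induced by $(y,m)\mapsto(0,Sy)$. The operators $X_S$ commute and depend linearly on $S$. They map $\mathcal V_w$ to $\mathcal V_{w+2}$, and $u_S=\exp X_S$.

\begin{lemma}\label{lem:sl2}
Let $\|S\|+\|S^{-1}\|\lesssim1$, let $n\ge1$, and let $w\le-n$. Then $|X_S^nv|\gtrsim|v|$ for all $v\in\mathcal V_w$.
\end{lemma}

\begin{proof}
Conjugation by $(y,m)\mapsto(y,Sm)$ preserves the weights and reduces the claim to $S=I$. Then $X_I$ is the raising operator for the natural action of $\mathfrak{sl}_2$ on $\bigwedge^i(\R^2\otimes\R^d)$. In every finite dimensional representation of $\mathfrak{sl}_2$, the $n$th power of the raising operator is injective on the weight spaces with $w\le-n$.
\end{proof}

\section{Proof of Theorem \ref{thm:mean}}\label{sec:proof}

Let $\cF$ be a compact set of nondegenerate cubic forms that contains $D^3\phi(x)$ for all $x$ near $K$. All constants below depend on $\phi$ only through $\cF$ and bounds for finitely many derivatives near $K$. This gives the uniformity stated in the theorem. By compactness there is $c_0>0$ such that every $C\in\cF$ has the following properties.
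\begin{enumerate}
\item[(a$'$)] There is a unit vector $\nu$ with $|\det C(\nu)|\ge c_0$.
\item[(b$'$)] For each unit vector $y$ there is a two-dimensional subspace $\Pi$ such that $|C(z)y|=|C(y)z|\ge c_0|z|$ for all $z\in\Pi$.
\end{enumerate}

Let $\e_0>0$ be small in terms of $\cF$. We call a map $B$ from $[-1,2]^d$ to symmetric matrices \emph{admissible} if it is within $\e_0$, in the $C^4$ norm, of the linear map $z\mapsto C(z)$ for some $C\in\cF$.

\subsection{Estimate for one subgroup}
Fix an admissible map $B$ and a decomposable unit vector $v\in\bigwedge^i\R^{2d}$, where $1\le i\le d$. Put
\begin{equation}\label{eq:PG}
P(z):=u_{B(z)}v,\qquad G(z):=\max_{w\ge2-i}|P_w(z)|.
\end{equation}
Note that $|P|\sim1$ and $\|P\|_{C^4}\lesssim1$. We begin with an estimate near one point.

\begin{lemma}\label{lem:point}
There is $c>0$ with the following property. Let $z_0\in[0,1]^d$, and suppose that $\delta:=|P_w(z_0)|>0$ and $|P_{w'}(z_0)|\le\delta$ for all $w'>w$. Then for $0<\ell\le c\delta$ and $a\ge1$,
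\[
\int_{|z-z_0|\le\ell}|g_aP(z)|^{-1/2}\,dz\lesssim\delta^{-1/2}\,\ell^{d-1}\,a^{\max(0,-\frac w2-2)} .
\]
\end{lemma}

\begin{proof}
If $c$ is small, then $|P_w|\ge\delta/2$ on the ball. This proves the lemma when $w\ge0$.

Let $w<0$. Put $n=1$ if $w\in\{-1,-2\}$, and $n=3$ if $w\le-3$. Let $\partial$ be the derivative in the direction $\nu$ from (a$'$), and write $X_j=X_{\partial^jB}$. Since these operators commute,
\[
\partial P_{w+2}=X_1P_w,\qquad\partial^3P_{w+6}=X_1^3P_w+3X_1X_2P_{w+2}+X_3P_{w+4}.
\]
The matrix $\partial B$ has bounded inverse, and $X_2,X_3=O(\e_0)$. By Lemma \ref{lem:sl2} and the hypothesis on the higher weights, $|\partial^nP_{w+2n}(z_0)|\gtrsim\delta$. If $c$ is small, one real coordinate $p$ of $P_{w+2n}$ therefore satisfies $|\partial^np|\gtrsim\delta$ on the whole ball.

Let $I$ be a chord of the ball in the direction $\nu$. The one-dimensional sublevel set estimate gives
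\[
|\{z\in I:|p(z)|\le\delta s\}|\lesssim s^{1/n},\qquad s>0 .
\]
On $I$ we have $|g_aP|\gtrsim a^w(\delta+a^{2n}|p|)$. For $n=1$ it follows that
\[
\int_I|g_aP|^{-1/2}\lesssim a^{-\frac w2-1}\int_I|p|^{-1/2}\lesssim\delta^{-1/2}.
\]
For $n=3$ we split $I$ according to the size $2^j$ of $1+a^6|p|/\delta$, and get
\[
\int_I|g_aP|^{-1/2}\lesssim\delta^{-1/2}a^{-\frac w2}\sum_{j\ge0}2^{-j/2}(2^ja^{-6})^{1/3}\lesssim\delta^{-1/2}a^{-\frac w2-2}.
\]
Integration over the chords gives the factor $\ell^{d-1}$.
\end{proof}

Lemma \ref{lem:point} is too weak at the lowest weight $w=-i$. Condition (b) shows that this weight dominates only near a set of codimension two, which is small enough to be ignored.

\begin{lemma}\label{lem:one}
For $a\ge1$, we have
\begin{equation}\label{eq:one}
\int_{[0,1]^d}|g_aP(z)|^{-1/2}\,dz\lesssim a^{\max(0,\frac i2-3)} .
\end{equation}
Moreover, for $\delta_1>0$ the part of the integral where $G\le\delta_1$ is $\lesssim\delta_1^{1/2}a^{\max(0,\frac i2-3)}$.
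\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:codim}
|\{z\in[-1,2]^d:G(z)\le\delta\}|\lesssim\delta^2 .
\end{equation}
We may assume that $\delta$ is small and that the set is not empty. The two lowest components of $P$ are
\[
P_{-i}(z)=v_{-i},\qquad P_{2-i}(z)=v_{2-i}+X_{B(z)}v_{-i}.
\]
Since $|P|\sim1$, we must have $|v_{-i}|\sim1$. The vector $v_{-i}$ is the image of $v$ under the projection $(y,m)\mapsto(y,0)$, so it is decomposable. Write
\[
v_{-i}=|v_{-i}|\,(y_1,0)\wedge\dots\wedge(y_i,0)
\]
with $y_1,\dots,y_i$ orthonormal. The $i$ terms of $X_Sv_{-i}$ given by the product rule are orthogonal, so $|X_Sv_{-i}|\gtrsim|Sy_1|$ for every $S$. Thus any two points $z,z'$ of our set satisfy
\[
|(B(z)-B(z'))y_1|\lesssim\delta .
\]
Let $\Pi$ be the subspace given by (b$'$) for $y_1$. If $z-z'\in\Pi$, the left side is at least $\frac{c_0}2|z-z'|$, because $B$ is admissible. So every translate of $\Pi$ meets our set in a subset of diameter $O(\delta)$. Fubini's theorem gives \eqref{eq:codim}. In particular, $G>0$ almost everywhere.

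For dyadic $\delta\lesssim1$, take a maximal $c\delta$-separated subset of $\{z\in[0,1]^d:\delta\le G(z)<2\delta\}$. Since $G$ is Lipschitz, \eqref{eq:codim} shows that this subset has $O(\delta^{2-d})$ points. At each of them we apply Lemma \ref{lem:point} with $\ell=c\delta$ and with a weight $w\ge2-i$ at which the maximum in \eqref{eq:PG} is attained. As $-\frac w2-2\le\frac i2-3$, we obtain
\[
\int_{\{\delta\le G<2\delta\}}|g_aP|^{-1/2}\lesssim\delta^{2-d}\,\delta^{-1/2}\,\delta^{d-1}\,a^{\max(0,\frac i2-3)}=\delta^{1/2}a^{\max(0,\frac i2-3)} .
\]
Summing over $\delta$ proves both claims.
\end{proof}

\subsection{Estimate for the heights}\label{sec:heights}
Write $S(x)=\lambda D^2\phi(x)$. By Lemma \ref{lem:weyl}, it suffices to prove
\begin{equation}\label{eq:goal}
\int_K\alpha(g_Nu_{S(x)})^{1/2}\,dx\lesssim r^{d/2}(N/r)^\kappa .
\end{equation}
Let $A$ be a large constant, and introduce the scales
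\[
r_j:=2^jAr,\qquad\ell_j:=\lambda^{-1}r_j^{-2}=4^{-j}\ell_0,\qquad j\ge0 .
\]
Note that $\ell_0\le A^{-2}$. Cover $K$ by cubes of side $\ell_0$ that meet $K$ and have total volume $O(1)$. Fix one such cube $q_0$, and let $\cQ_j$ be its partition into $4^{jd}$ cubes of side $\ell_j$. For $q=x_q+[0,\ell_j]^d\in\cQ_j$, define
\[
h_q:=g_{r_j}u_{S(x_q)},\qquad B_q(z):=\ell_j^{-1}\big(D^2\phi(x_q+\ell_jz)-D^2\phi(x_q)\big).
\]
If $A$ is large, every $B_q$ is admissible, with $C=D^3\phi(x_q)$. For $x=x_q+\ell_jz\in q$ and $J\ge j$, we have
\begin{equation}\label{eq:cocycle}
g_{r_J}u_{S(x)}=g_{2^{J-j}}\,u_{B_q(z)}\,h_q .
\end{equation}
In particular, $g_{r_j}u_{S(x)}$ and $h_q$ differ by a bounded left factor with bounded inverse. The same is true of $h_q$ and $h_{\hat q}$, where $\hat q\in\cQ_{j-1}$ is the cube containing $q$.

Fix $\eta>0$ with $\eta d^2\le\min(\kappa,\frac12)$, and put $\gamma_i:=\kappa-\eta(d-i)^2$ for $0\le i\le2d$. Then $\gamma_i=\gamma_{2d-i}$, and
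\begin{equation}\label{eq:gamma}
\gamma_i\ge\max\big(0,\tfrac i2-3\big)\quad(i\le d),\qquad\tfrac12(\gamma_{i-l}+\gamma_{i+l})\le\gamma_i-\eta\quad(l\ge1).
\end{equation}
Define
\[
m_i(j):=4^{-jd}\sum_{q\in\cQ_j}\alpha_i(h_q)^{1/2},\qquad M(j):=\max_{0\le i\le2d}2^{-\gamma_ij}m_i(j).
\]
We claim that
\begin{equation}\label{eq:claim}
M(J)\lesssim M(0)\qquad\text{for all }J\ge0 .
\end{equation}

Let us first see that the claim implies \eqref{eq:goal}. Adding an integral symmetric matrix to $S$ does not change $u_S\Z^{2d}$, so $\alpha(u_S)\lesssim1$ for all $S$. Since all weights are at least $-d$, it follows that $M(0)\lesssim r^{d/2}$. Choose $J\ge0$ with $2^J\sim N/r$. Then $r_J\sim N$, and the mean of $\alpha(g_Nu_{S(x)})^{1/2}$ over $q_0$ is
\[
\lesssim\sum_im_i(J)\lesssim2^{\kappa J}M(J)\lesssim r^{d/2}(N/r)^\kappa .
\]
Summing over $q_0$ gives \eqref{eq:goal}.

It remains to prove \eqref{eq:claim}. Fix $1\le i\le d$. For every cube $q$, choose a primitive subgroup $\Delta_q$ of rank $i$ at which $\alpha_i(h_q)$ is attained, and write $v_q=v_{\Delta_q}$. Call $q$ \emph{new} if $q=q_0$ or $\Delta_q\ne\Delta_{\hat q}$. Every $q'\in\cQ_J$ lies in a new cube $q$, possibly equal to $q'$, with $\Delta_q=\Delta_{q'}$. Hence \eqref{eq:cocycle} gives
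\begin{equation}\label{eq:duhamel}
m_i(J)\lesssim\sum_{j=0}^JI_i(j,J),
\end{equation}
where
\[
I_i(j,J):=4^{-jd}\sum_{q\in\cQ_j\text{ new}}\ \int_{[0,1]^d}\big|g_{2^{J-j}}u_{B_q(z)}h_qv_q\big|^{-1/2}\,dz .
\]
We apply Lemma \ref{lem:one} to the vectors $h_qv_q/|h_qv_q|$. By \eqref{eq:gamma},
\begin{equation}\label{eq:I1}
I_i(j,J)\lesssim2^{\gamma_i(J-j)}\,4^{-jd}\sum_{q\in\cQ_j\text{ new}}\alpha_i(h_q)^{1/2}.
\end{equation}
In particular, $I_i(0,J)\lesssim2^{\gamma_iJ}M(0)$.

Let $j\ge1$, and let $q\in\cQ_j$ be new. Both $|h_{\hat q}v_q|^{-1}$ and $|h_{\hat q}v_{\hat q}|^{-1}$ are comparable to $\alpha_i(h_q)$, and the two subgroups are distinct. So \eqref{eq:submod} gives
\[
\alpha_i(h_q)^{1/2}\lesssim\sum_{l=1}^i\big(\alpha_{i-l}(h_{\hat q})\,\alpha_{i+l}(h_{\hat q})\big)^{1/4}.
\]
We insert this into \eqref{eq:I1}. By the Cauchy--Schwarz inequality and \eqref{eq:gamma},
\begin{equation}\label{eq:I2}
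I_i(j,J)\lesssim2^{\gamma_i(J-j)}\sum_{l=1}^i\big(m_{i-l}(j-1)\,m_{i+l}(j-1)\big)^{1/2}\lesssim2^{\gamma_iJ}\,2^{-\eta j}M(j-1).
\end{equation}
The ranks $i>d$ are covered by \eqref{eq:dual}, and $m_0=1\le M(0)$. Therefore \eqref{eq:duhamel} yields
\[
M(J)\le C_1M(0)+C_1\sum_{j=0}^{J-1}2^{-\eta j}M(j),
\]
where $C_1$ does not depend on $J$. By induction,
\[
M(J)\le C_1M(0)\prod_{j=0}^{J-1}(1+C_12^{-\eta j}).
\]
The infinite product converges. This proves \eqref{eq:claim} and Theorem \ref{thm:mean}.

\section{Proof of Theorem \ref{thm:rigid}}

In this section $d\ge7$, $\kappa=\frac d2-3$, the boundary of $\Omega$ is real analytic, and $\Omega$ is not a rational ellipsoid. The support function $H$ is then real analytic on $\R^d\setminus\{0\}$. If $\Omega$ is an ellipsoid, we center it at the origin.

We need one fact from affine geometry. Write a hypersurface with nonvanishing Gaussian curvature as a graph over its tangent space at a point. Its Fubini--Pick cubic form vanishes at that point exactly when the cubic Taylor term is divisible by the quadratic term. By the theorem of Pick and Berwald, a connected hypersurface on which this form vanishes identically lies in a quadric; see \cite[Chapter II, Theorem 4.5]{NS}.

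In \S\ref{sec:proof}, the rate $\kappa$ can be attained only by subgroups of rank $d$ with top weight $2-d$. The next lemma shows that this case is rare.

\begin{lemma}\label{lem:null}
Let $\Delta\subset\Z^{2d}$ be primitive of rank $d$. Let $Z$ be the set of $x\ne0$ for which $u_{D^2H(x)}v_\Delta$ has top weight $2-d$. Then $Z$ has $(d-1)$-dimensional Hausdorff measure zero.
\end{lemma}

\begin{proof}
Write $F(x)=u_{D^2H(x)}v_\Delta$, and let $\Delta_\R$ be the span of $\Delta$. Fix $x\in Z$, and put $Q=D^2H(x)$ and $C=D^3H(x)$. The condition on the top weight means that the projection of $u_Q\Delta_\R$ to the second factor of $\R^{2d}$ is a line $\R\mu$. Hence
\begin{equation}\label{eq:Y}
Y\times\{0\}\subset u_Q\Delta_\R
\end{equation}
for a hyperplane $Y\subset\R^d$. If $y_1,\dots,y_{d-1}$ is a basis of $Y$, then $F_{2-d}(x)$ is a nonzero multiple of $(y_1,0)\wedge\dots\wedge(y_{d-1},0)\wedge(0,\mu)$.

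The smooth map $F_{4-d}$ vanishes on $Z$. Its derivative at $x$ is $z\mapsto X_{C(z)}F_{2-d}(x)$, and the kernel of this derivative is
\[
Y':=\{z:C(z)Y\subset\R\mu\}.
\]
By \eqref{eq:euler}, $C(x)$ has rank $d-1>2$, so $x\notin Y'$. Thus, near $x$, the set $Z$ lies in a smooth hypersurface transverse to the rays from the origin. If $Y'$ has codimension at least two, then near $x$ the set $Z$ even lies in a submanifold of codimension two. Call $x$ \emph{exceptional} if $Y'$ is a hyperplane. It suffices to prove that the directions of the exceptional points form a null subset of the sphere.

Let $x$ be exceptional. The trilinear form $C$ vanishes on the product of the three hyperplanes $Y'$, $Y$ and $\mu^\perp$. We claim that they coincide. Otherwise label them $Y_1,Y_2,Y_3$ with $Y_1\ne Y_2$, and take $0\ne y\in Y_1\cap Y_2$. For $z\in Y_3$, the functional $C(y,z,\cdot)$ vanishes on $Y_1+Y_2=\R^d$. So $C(y)$ has rank at most one, contrary to Lemma \ref{lem:hom}. Hence $C[z]=0$ for all $z\in Y$, and $x\notin Y$.

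Let $T_x=\nabla H(x)^\perp$, and write $z=z_1x+z'$ with $z'\in T_x$. By \eqref{eq:euler},
\[
C[z]=-3z_1Q[z']+C[z'].
\]
Since $x\notin Y$, we have $Y=\{z_1=f(z')\}$ for a linear function $f$. Therefore
\begin{equation}\label{eq:div}
C[z']=3f(z')Q[z'],\qquad z'\in T_x .
\end{equation}
The level set of $H$ through $x$ consists, near $x$, of the points $x+z$ with
\[
H(x)z_1=-\tfrac12Q[z']-\tfrac16C[z']+O(|z'|^4).
\]
So \eqref{eq:div} says that the Fubini--Pick form of $\{H=1\}$ vanishes at $x/H(x)$.

Suppose that $\Omega$ is not an ellipsoid. Then its polar body $\{H\le1\}$ is not an ellipsoid, and the Fubini--Pick form of $\{H=1\}$ does not vanish identically. This form is real analytic, so its zero set is null, as required.

Suppose that $\Omega$ is an ellipsoid. Then $H(x)=(x\cdot Dx)^{1/2}$ for a positive definite matrix $D$, and no nonzero multiple of $D$ is rational. For $z'\in T_x=(Dx)^\perp$, the function $H(x+z')$ is even in $z'$. So $f=0$ and $Y=T_x$. Also $Qy=Dy/H(x)$ for $y\in T_x$. By \eqref{eq:Y},
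\[
\{(y,-Dy/H(x)):y\in T_x\}\subset\Delta_\R .
\]
If $x$ and $x'$ were nonparallel exceptional points, the two corresponding hyperplanes of $\Delta_\R$ would share a nonzero vector. This forces $H(x)=H(x')$. Since $T_x+T_{x'}=\R^d$, the rational subspace $\Delta_\R$ would then be the graph of $-D/H(x)$, a contradiction. So all exceptional points lie on one line.
\end{proof}

\begin{proposition}\label{prop:little}
For every compact set $K\subset\R^d\setminus\{0\}$, we have
\[
\int_K\Theta_N(D^2H(x))\,dx=o(N^{d-3})\qquad\text{as }N\to\infty .
\]
\end{proposition}

\begin{proof}
We follow \S\ref{sec:heights} with $\phi=H$ and $\lambda=1$. The cubes and the subgroups $\Delta_q$ do not depend on $N$. We must show that $m_i(J)=o(2^{\kappa J})$. For $i\ne d$ this follows from \eqref{eq:claim}, since $\gamma_i<\kappa$. For $i=d$, \eqref{eq:claim} and \eqref{eq:I2} give $I_d(j,J)\lesssim2^{\kappa J-\eta j}$. By \eqref{eq:duhamel} and dominated convergence, it suffices to prove for each fixed cube $q$ that
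\begin{equation}\label{eq:little}
\int_{[0,1]^d}|g_aP(z)|^{-1/2}\,dz=o(a^\kappa)\quad\text{as }a\to\infty,\qquad P(z):=u_{B_q(z)}\frac{h_qv_q}{|h_qv_q|}.
\end{equation}
Let $G$ be as in \eqref{eq:PG}, and let $Z'\subset[0,1]^d$ be the set where $P$ has top weight $2-d$. By \eqref{eq:cocycle} and Lemma \ref{lem:null}, $Z'$ has $(d-1)$-dimensional measure zero.

Fix $\delta>0$. By Lemma \ref{lem:one}, the set $\{G\le\delta\}$ contributes $O(\delta^{1/2}a^\kappa)$ to \eqref{eq:little}. The set $Z'\cap\{G\ge\delta\}$ is compact. Cover it by finitely many open balls centered in it, with radii $\ell\le c\delta$ satisfying $\sum\ell^{d-1}\le\delta$. By Lemma \ref{lem:point} with $w=2-d$, these balls contribute $O(\delta^{1/2}a^\kappa)$.

The rest of $\{G\ge\delta\}$ is compact, and at each of its points the top weight is at least $4-d$. We cover it by finitely many balls on which Lemma \ref{lem:point} applies with this top weight. It contributes $O_{\delta,q}(a^{\max(0,\frac d2-4)})=o(a^\kappa)$. Since $\delta$ is arbitrary, \eqref{eq:little} follows.
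\end{proof}

We can now finish the proof of Theorem \ref{thm:rigid}. Fix $R\ge1$, and take $V=Rt$ in \eqref{eq:basic}. The first term is $t^{d-2}/R$. By \eqref{eq:terms}, there is $R'$ depending on $R$ such that the terms with $U/t\notin[1/R',R']$ contribute at most $t^{d-2}/R$.

There remain $O_R(1)$ terms, and for them we use \eqref{eq:local}. Here $N\sim_Rt^{1/3}$ and $\lambda\sim_R1$. Since $\lambda D^2H(x)=D^2H(x/\lambda)$, Proposition \ref{prop:little} gives $\cS(U)=o(t^{-1})$. So each remaining term is $o(t^{d-2})$, and
\[
\limsup_{t\to\infty}t^{2-d}E(t)\lesssim R^{-1}.
\]
Letting $R\to\infty$ gives $E(t)=o(t^{d-2})$. The converse was shown in \S\ref{sharp}.

\section{Proof of Proposition \ref{prop:near}}

We may assume that $\delta\ge1/t$, and we put $V=1/\delta$. After splitting $\Sigma$ into finitely many parts, we may assume that it lies in a patch which the Gauss map sends diffeomorphically to a small cap. For $\xi$ in the cone over this cap, let $p(\xi)$ be the point of the patch with normal direction $\xi$, and put $H(\xi)=\xi\cdot p(\xi)$. Then $H$ is homogeneous of degree one and $\nabla H=p$. So $D^2H$ has rank $d-1$, and $H$ is nondegenerate by Lemma \ref{lem:hom}.

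Let $\sigma$ be a measure on the patch with a smooth, compactly supported, nonnegative density that is positive on $\Sigma$. By stationary phase \cite[Theorem 7.7.14]{Ho},
\begin{equation}\label{eq:sigma}
\widehat\sigma(\xi)=\sum_\pm a_\pm(\xi)\,e(\mp H(\pm\xi))+O\big(|\xi|^{-\frac{d+1}2}\big),\qquad|\xi|\ge1 .
\end{equation}
Here $a_\pm$ are smooth and homogeneous of degree $-\frac{d-1}2$, and $a_\pm(\pm\,\cdot)$ are supported in a closed subcone of the domain of $H$.

Let $\rho\ge0$ be smooth and compactly supported, with $\rho\ge1$ on the ball of radius two. If $\operatorname{dist}(k,t\Sigma)\le\delta$, then
\[
\int\rho\Big(\frac{k-ty}\delta\Big)d\sigma(y)\gtrsim\Big(\frac\delta t\Big)^{d-1}.
\]
Summing over $k\in\Z^d$ and using Poisson summation, we find that the number of such $k$ is
\[
\lesssim\delta t^{d-1}\sum_{k\in\Z^d}\widehat\rho(\delta k)\,\widehat\sigma(tk).
\]
The term $k=0$ is $O(t^{d-1}/V)$, and the error term in \eqref{eq:sigma} contributes $O((tV)^{\frac{d-3}2})$. The main terms with $|k|\sim U$ contribute
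\[
\lesssim\frac UV\Big(1+\frac UV\Big)^{-d-1}(tU)^{\frac{d-1}2}\cS(U),
\]
where $\cS(U)$ is defined as before, with $\psi$ supported in the subcone. So the count is bounded by the right side of \eqref{eq:basic}, and \eqref{eq:SU} still holds. Since $V\le t$, the sum over $U$ is at most its value for $V=t$. That value is $O(t^{d-2})$ for $d\ge7$ and $O(t^{4+\e})$ for $d=6$, which proves the proposition.

\end{document}
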